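# Finite-time blow-up for the generalized derivative nonlinear Schrödinger equation at every supercritical power

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\sigma>1$, the equation $iu_t+u_{xx}+i|u|^{2\sigma}u_x=0$ on the line has $H^2$ solutions that blow up in finite time. The mass and any finite set of blow-up points can be prescribed. The singularities are self-similar, with the rate predicted numerically by Liu, Simpson and Sulem. The main step is the construction of infinitely many self-similar profiles for each $\sigma>1$, by averaging and a topological matching argument.

## 1. Introduction

We study
$$
iu_t+u_{xx}+i|u|^{2\sigma}u_x=0,\qquad x\in\mathbb R. \tag{1}
$$
For $\sigma=1$ this is a gauge form of the integrable derivative NLS and is $L^2$-critical. For $\sigma>1$ it is $L^2$-supercritical.

Hayashi [H] studied the critical equation with an added quintic term. He related the sign of the momentum of its algebraic soliton to stability and to the mass threshold for global existence. Behind such thresholds lies a basic question: can the derivative nonlinearity in (1) produce a singularity on the line?

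**Previous results.** For $\sigma=1$ it cannot: Bahouri and Perelman [BP] proved that all $H^1$ solutions are global. Stability of the algebraic soliton for $\sigma=1$ was recently proved by Shen, Wu and Yang [SWY].

For $\sigma>1$, local well-posedness in $H^1$ and $H^2$ is due to Hayashi and Ozawa [HO]. Sufficient conditions for global existence are given in [FHI], and stability and instability of solitons are studied in [LSS1].

Liu, Simpson and Sulem [LSS2] observed self-similar blow-up numerically and derived the profile equation. Cher, Simpson and Sulem [CSS] analysed it by numerics and formal asymptotics as $\sigma\to1$. On a half-line, a virial argument gives blow-up for the derivative NLS [W], but on the line the virial identity contains a term of indefinite sign. Constructions of self-similar profiles for the power NLS, such as [BMR, DF], use a reflection or radial symmetry that (1) lacks.

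To our knowledge, neither blow-up on the line nor the existence of a finite-energy blow-up profile had been proved for (1) for any $\sigma$. We prove both for all $\sigma>1$.

**Results.** Fix $\sigma>1$. For $h>0$ put
$$
\mu=\frac1{2\sigma},\qquad \delta=1-2\mu\in(0,1),\qquad \nu=\mu+\frac ih .
$$
The function
$$
S(t,x)=\lambda^{-\nu}Q(hx/\lambda),\qquad \lambda=\sqrt{2h|t|},\quad t<0,
$$
solves (1) exactly when
$$
h^2Q''+ih\big(y+|Q|^{2\sigma}\big)Q'-(1-ih\mu)Q=0. \tag{2}
$$
This is the profile equation of [LSS2], with the independent variable rescaled.

**Theorem 1.** *For every $\sigma>1$ there are arbitrarily small $h>0$ for which (2) has a solution on $\mathbb R$ satisfying*
$$
Q(y)\sim c_\pm|y|^{-\nu}\Big(1+\sum_{j\ge1}a_j^\pm y^{-2j}\Big)\quad(y\to\pm\infty),\qquad c_\pm\neq0. \tag{3}
$$
*The expansions can be differentiated any number of times. In particular $Q'\in L^2$.*

**Theorem 2.** *Let $\sigma>1$ and $M>0$, let $x_1,\dots,x_m$ be distinct points, and let $Q$ be as in Theorem 1. There is a solution $u\in C([t_0,0);H^2(\mathbb R))$ of (1), with $\|u\|_{L^2}^2=M$, such that*
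$$
u(t)-\sum_{j=1}^m\chi_j\,S(t,\cdot-x_j)
$$
*converges in $H^2$ as $t\uparrow0$. Here the $\chi_j$ are smooth cutoffs with disjoint compact supports, equal to $1$ near $x_j$. In particular, for some $C_1,C_2>0$,*
$$
\|u_x(t)\|_{L^2}\sim C_1|t|^{-\frac{\sigma+1}{4\sigma}},\qquad \|u(t)\|_{L^\infty}\sim C_2|t|^{-\frac1{4\sigma}}.
$$

Together with [BP], this gives a sharp statement.

**Corollary.** *For $\sigma\ge1$, all $H^1$ solutions of (1) are global if and only if $\sigma=1$.*

We do not claim that these singularities are stable, or that our profiles include the single-hump profile seen numerically.

**Method.** For small $h$, solutions of (2) oscillate rapidly, while two fluxes $J$ and $E$ vary slowly. We shoot from $-\infty$ and from $+\infty$, and match the two solutions after a prescribed large number of oscillations. The matching requires only sign information. One sign comes from the momentum of the algebraic soliton, which for $\sigma>1$ is opposite in sign to the stable case of [H]. Another comes from an exact monotonicity formula. Sections 2–6 prove Theorem 1, and Section 7 proves Theorem 2.

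## 2. The profile equation

Throughout, $0<h\le1$. For a solution of (2) define real quantities by
$$
\rho=|Q|^2,\qquad q+ip=h\bar QQ',\qquad g=\frac{\rho^\sigma}{\sigma+1},\qquad s=y+\rho^\sigma,
$$
$$
J=2p+(y+g)\rho,\qquad E=h^2|Q'|^2-\rho .
$$
Direct differentiation gives
$$
h\rho'=2q,\qquad hq'=E+2\rho+sp,\qquad J'=\delta\rho,\qquad E'=-2\mu p. \tag{4}
$$
Thus $J$ is strictly increasing unless $Q\equiv0$.

Since $2|p|\le E+2\rho$, the definition of $J$ gives $\rho\le C(1+|J|+|E|)$ on bounded intervals. By (4) and Gronwall's inequality, all solutions are global. Moreover, a bound on $(Q,hQ')$ at one point gives a bound on any compact interval, uniformly in $h$.

We regard $p=\frac12\big(J-(y+g)\rho\big)$ as a function of $(\rho,J,y)$, so that $p_\rho=-s/2$. Then
$$
q^2=\Gamma:=E\rho+\rho^2-p^2,\qquad \Gamma_\rho=E+2\rho+sp .
$$
Where $\rho>0$, set
$$
\alpha=q/\rho,\qquad v=p/\rho,\qquad U=p^2/\rho-\rho,\qquad R=|Q|,
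$$
$$
W=v^2+sv+1=\tfrac14(J/\rho+\sigma g)^2+1-\tfrac14s^2 . \tag{5}
$$
We have
$$
E=\rho(\alpha^2+v^2-1),\qquad \Gamma=\rho(E-U),\qquad h^2R''=WR,
$$
$$
U_\rho=-W,\qquad U_J=v,\qquad U_y=-p .
$$

We use three further identities. The first is
$$
E+J=|hQ'+iQ|^2+(y-2+g)\rho. \tag{6}
$$
The second concerns $H=J+yE+2\mu hq$:
$$
H'=(1+2\mu)\big(h^2|Q'|^2+gp\big)\ge\tfrac12h^2|Q'|^2-g^2\rho. \tag{7}
$$
For the third, put
$$
b(t)=\frac{\sigma}{\sigma+1}t^{1+1/\sigma}=\max_{\rho\ge0}\,(t-g)\rho\quad(t\ge0),\qquad \kappa=\frac{(1+\delta)^{2-\delta}}{3-\delta}.
$$
Here $\kappa<1$, because $(1+\delta)^{2-\delta}\le(1+\delta)(1+\delta-\delta^2)<3-\delta$. Define
$$
\Phi=2\sigma E+yJ-\kappa|y|\,b(|y|)\mathbf 1_{y<0}.
$$
Then
$$
\Phi'=\big(g+(1+\delta)y\big)\rho+b\big((1+\delta)|y|\big)\mathbf 1_{y<0}\ \ge0. \tag{8}
$$

**Lemma 1 (tails).** *For each sign and each $A\ge0$ there is a solution of (2) satisfying (3) at $\pm\infty$ with $c_\pm=\sqrt A$. It vanishes identically if $A=0$, and $(Q,Q')$ is continuous in $(y,A,h)$.*

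*For every $\bar A$ there is $Y$ such that, uniformly for $A\le\bar A$, $h\le1$ and $\pm y\ge Y$,*
$$
\rho=A|y|^{-2\mu}\big(1+O(|y|^{-1})\big),\quad J=\pm A|y|^{\delta}\big(1+O(|y|^{-1})\big),\quad h^2|Q'|^2=O(\rho/|y|). \tag{9}
$$

We call these the *right* $(+)$ and *left* $(-)$ solutions of amplitude $A$.

*Proof.* In the variables $z=\nu+yQ'/Q$ and $\ell=|y||Q|^{2\sigma}$, equation (2) reads
$$
z'+\frac{iy}hz=\frac{(z-\nu)(1+\nu-z\mp i\ell/h)}y,\qquad \ell'=\frac{2\sigma\ell\operatorname{Re}z}y .
$$
This system has a recursively determined formal solution $z=\sum_{j\ge1}z_jy^{-2j}$, $\ell=A^\sigma+\sum_{j\ge1}\ell_jy^{-2j}$. Truncate it so that the error in the equations is $O(|y|^{-N-1})$, and integrate the equations for the remainder from $\pm\infty$.

The integrating factor $e^{iy^2/(2h)}$ has modulus one, and the right sides have local Lipschitz constant $C/|y|$. On a distant half-line, the integral operator therefore has Lipschitz constant $C/N$ in the norm $\sup|y|^N|\cdot|$. For large $N$ it is a contraction, locally uniformly in $(A,h)$.

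By uniqueness, the fixed point is independent of large $N$. The equations then give the differentiated expansions. Set $Q=\sqrt A|y|^{-\nu}\exp\int_{\pm\infty}^yz(\xi)\,d\xi/\xi$.

To prove (9), let $A>0$. Consider the largest half-line in $\{\pm y\ge Y\}$ on which $\alpha^2+v^2\le1$ and $\rho\le2A|y|^{-2\mu}$. There $g=O(|y|^{-1})$ and $J/\rho=y+O(1)$, so $J'/J=\delta/y+O(y^{-2})$. This gives the first two estimates. Next,
$$
H=\rho\big(y(\alpha^2+v^2)+2v+g+2\mu h\alpha\big)
$$
tends to zero at infinity. Hence (7) gives $\pm H\le C\rho/|y|$, and so $\alpha^2+v^2\le C/|y|$. For large $Y$, depending only on $\bar A$ and $\sigma$, these estimates improve both assumptions. The half-line is therefore all of $\{\pm y\ge Y\}$. ∎

**Lemma 2 (the main well).** *Let $y<2$ and $J\in\mathbb R$. On $\{\rho>0:\ s>-2\}$, the function $W$ has exactly one zero $\rho_b=\rho_b(J,y)$. At this zero $s\ge2$ and $W_\rho<0$. It is the unique global minimum point of $U$, and $U(\rho_b)<U(0+)$.*

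*Proof.* A zero with $s>-2$ must have $s\ge2$ and $v<0$. At such a point
$$
W_\rho=-\frac{(2v+s)^2}{2\rho}+\sigma\rho^{\sigma-1}v<0.
$$
Also $W>0$ where $|s|<2$, and $W\to-\infty$ as $\rho\to\infty$. This proves existence and uniqueness, and shows that $\rho_b$ minimizes $U$ on $\{s>-2\}$.

If $p\le0$ for all $\rho$, then $W>0$ where $s\le0$, so $U$ strictly decreases on $(0,\rho_b)$. Otherwise the concave function $p$ has a largest zero $\rho_2>0$, and $s\ge0$ there. Then $U(\rho_b)\le-\rho_2$, whereas $U(\rho)\ge-\rho>-\rho_2$ wherever $s\le-2$. ∎

For $y<2$ put $D=E-U(\rho_b)$. This is a continuous nonnegative function of $(y,Q,hQ')$, and it vanishes only when $(\rho,q)=(\rho_b,0)$.

A *crossing* of a solution is a point $y<2$ where $\rho(y)=\rho_b(J(y),y)$. At a crossing, $q^2=\rho_bD$. We call the crossing *downward* if $q<0$.

**Lemma 3.** *Consider solutions with $(Q,hQ')$ uniformly bounded on a compact interval $I\subset(-2,2)$. If $J\le-h^{3/2}$ on $[y',y'']\subset I$, then*
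$$
y''-y'\le C\big(|J(y')|^{1/2}+h^{1/4}\big).
$$

*Proof.* Since $J\ne0$, we have $\rho>0$. For small $\rho$, (5) gives $W\ge c(1+J^2/\rho^2)$, and hence $WR\ge c|J|^{1/2}$. For the remaining values of $\rho$, $W$ is bounded below. Thus
$$
h^2R''\ge c|J|^{1/2}-C\rho .
$$
Divide by $|J|^{1/2}$ and integrate. By (4), $\int\rho|J|^{-1/2}\le(2/\delta)|J(y')|^{1/2}$. The function $|J|^{-1/2}$ is monotone and at most $h^{-3/4}$, while $|hR'|\le C$. Integration by parts therefore gives $\big|\int h^2R''|J|^{-1/2}\big|\le Ch^{1/4}$. ∎

## 3. Averaging

For fixed $(y,J,E)$, the *frozen system* is
$$
\dot\rho=2q,\qquad\dot q=\Gamma_\rho,
$$
on the compact set $\Sigma=\{q^2=\Gamma,\ \rho\ge0,\ E+\rho\ge0\}$. We denote its time variable by $\xi$. Every orbit is an equilibrium, is periodic, or converges to equilibria. Its ergodic probability measures are therefore point masses at equilibria and time averages over periodic orbits.

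Take a sequence $h\to0$ and solutions with $(Q,hQ')$ locally bounded. Along a subsequence, their fluxes $(J_h,E_h)$ converge locally uniformly to locally Lipschitz functions $(J,E)$, and $(\rho,q)$ generates a Young measure. Write $\langle\cdot\rangle$ for integration against this measure at $y$.

For almost every $y$ the measure is supported on $\Sigma$. It is invariant under the frozen system, because $h\frac d{dy}f(\rho,q)\to0$ in distributions for each $f\in C^1$. This is the standard argument of [AV]. By (4),
$$
J'=\delta\langle\rho\rangle,\qquad E'=-2\mu\langle p\rangle\qquad\text{a.e.} \tag{10}
$$
We call $(J,E)$ a *limit trajectory*. Uniform statements for small $h$ are proved below by extracting a limit trajectory from a sequence of counterexamples.

On a frozen orbit in $\{s<0\}$,
$$
\frac d{d\xi}\frac q{|s|}=\frac{E+2\rho}{|s|}-p+\frac{2\sigma\rho^{\sigma-1}q^2}{s^2}\ge-p .
$$
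Consequently,
$$
\langle p\rangle\ge0\quad\text{for every invariant measure carried by }\{s<0\}. \tag{11}
$$

**Lemma 4.** *Consider a limit trajectory on a compact interval $I\subset(-\infty,2)$, with $D>0$ at one point.*

*(a) Then $D>0$ on $I$. For small $h$, every crossing in $I$ is transversal, and $(\rho-\rho_b)'$ has the sign of $q$ there.*

*(b) Suppose the number of downward crossings in a subinterval stays bounded as $h\to0$. Then $E$ is nonincreasing on that subinterval, and $J=E=0$ on its part with $y>-2$.*

*Proof.* (a) Let $p_b,v_b$ be the values of $p,v$ at $\rho_b$. By (10),
$$
D'=-2\mu\langle p-p_b\rangle-\delta v_b\langle\rho-\rho_b\rangle .
$$
If $D$ is small, Lemma 2 and compactness give $|\rho-\rho_b|^2\le CD$ and $0\le E-U\le D$ on $\Sigma$. Invariance gives
$$
0=\langle\Gamma_\rho\rangle=-\rho_bU_{\rho\rho}(\rho_b)\langle\rho-\rho_b\rangle+O(D).
$$
Hence $\langle\rho-\rho_b\rangle$ and $\langle p-p_b\rangle$ are $O(D)$. Thus $|D'|\le CD$, and $D>0$ on $I$. At a crossing, $h(\rho-\rho_b)'=2q+O(h)$ and $q^2=\rho_bD\ge c$.

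(b) By (a) and Lemma 2, an equilibrium in $\Sigma$ either has $s\le-2$ or is the origin $\rho=q=0$. In the latter case $J=E=0$.

At the maximum of $\rho$ on a periodic orbit we have $W<0$. Such an orbit therefore lies in $\{s<-2\}$ or crosses $\rho=\rho_b$. Suppose that orbits of the second kind had positive weight for a set of $y$ of positive measure. Then the solutions would come arbitrarily close to one such orbit, near an interior point of the subinterval. By continuous dependence in the variable $y/h$, they would follow it for arbitrarily many periods, contrary to the assumption.

The measures are thus carried by $\{s\le-2\}$ and the equilibrium at the origin. Now (10) and (11) give the monotonicity of $E$. For $y>-2$, only the origin is available. ∎

By (9), Lemma 4 applies to left solutions with amplitudes in any compact subset of $(0,\infty)$.

## 4. The left solutions

Fix $\theta\in(\kappa,1)$. In this section write $t=-2-y$. Let $y_*$ be the unique zero of $J$ for a left solution, with $y_*=\infty$ if there is none.

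**Lemma 5.** *For each limit trajectory of left solutions of amplitude $A>0$ there is $\tau>0$ with the following properties.*

- *On $t\ge\tau$, the limit $E$ is negative and nonincreasing in $y$. For small $h$ we have $s<-2$ and $J_h<0$ there.*
- *At $t=\tau$ we have $J=-\theta b(\tau)$ and $|E|\le\tau^{1/\sigma}$.*
- *We have $A\le2\tau^{2/\sigma}$ and $\theta b(\tau)\le A(\tau+4)^\delta$.*

*In particular, $\tau\to0$ as $A\to0$, and $\tau\to\infty$ as $A\to\infty$.*

*Proof.* Let $\tau$ be the infimum of those $t_0>0$ for which $E<0$ and $|J|<\theta b(t)$ on $t\ge t_0$. It is finite by (9). On any such half-line, $E_h<0$ and $|J_h|<b(t)$ for small $h$. In particular $|v|<1$.

At a point with $\rho^\sigma=t$ we would have
$$
v=1+\frac{J_h+b(t)}{2\rho}>1 .
$$
Since $\rho^\sigma<t$ for large $t$, it follows that $\rho^\sigma<t$ throughout. This says $s<-2$. By (11), $E$ is nonincreasing in $y$.

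The function $j=-J_h=\rho(t+2-2v-g)$ satisfies
$$
\frac{\sigma t}{\sigma+1}\rho\le(t-g)\rho\le j\le(t+4)\rho,\qquad\frac{dj}{dt}=\delta\rho. \tag{12}
$$
As $\delta(\sigma+1)/\sigma<1$, the ratio $j/t$ is nonincreasing in $t$. Since $b(t)=o(t)$ at $0$, this forces $\tau>0$. The limit $E$ stays negative by monotonicity, so $J=-\theta b(\tau)$ at $t=\tau$. The preceding conclusions thus hold on $t\ge\tau$.

On this half-line (12) gives
$$
\rho\le\frac{(\sigma+1)j(\tau)}{\sigma\tau}\le\tau^{1/\sigma}.
$$
Hence $|E|\le\tau^{1/\sigma}$ and $g\le\tau$. It follows that $j/(t-\tau)^\delta$ is nonincreasing and $j/(t+4)^\delta$ is nondecreasing in $t$. Both tend to $A$. Evaluate the first at $2\tau$, using $j(2\tau)\le2j(\tau)$, and the second at $\tau$. This gives the last two inequalities. ∎

**Lemma 6 (large amplitude).** *There is $A_1>1$ such that, for small $h$, the left solution of amplitude $A_1$ has $\Phi\ge1$ wherever $s\ge-2$ or $J\ge0$.*

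*Proof.* Such points lie to the right of $-2-\tau$. At $y=-2-\tau$, every limit trajectory satisfies
$$
\Phi\ge-2\sigma\tau^{1/\sigma}+(\tau+2)\big(\theta b(\tau)-\kappa b(\tau+2)\big).
$$
This exceeds $2$ for large $A$. Now use (8). ∎

**Lemma 7 (small amplitude).** *There is $A_0\in(0,1)$ with the following property. For every large $Y$ there is $c>0$ such that, for small $h$, the left solution of amplitude $A_0$ has $y_*<0$ and $E\le-c$ on $[-Y,y_*]$.*

*Proof.* We first claim that, for some $\eta\in(0,\frac12)$, every frozen invariant measure satisfies
$$
\langle p\rangle\ge0\qquad\text{if }|y+2|\le2\eta\text{ and }J,E\in[-\eta,0]. \tag{13}
$$

Otherwise there are ergodic measures with $\langle p\rangle<0$ and parameters $(y,J,E)\to(-2,0,0)$, where $J,E\le0$. By (11), their orbits meet $\{s\ge0\}$. The functions $\Gamma$ converge in $C^1_{\rm loc}$ to $\rho^2g(1-g/4)$, which describes the algebraic soliton. This limit is positive for $0<g<4$ and has a simple zero at $g=4$. So the orbits are eventually periodic, their minima tend to $0$, and their maxima tend to that zero.

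In the limit $v=1-g/2$. The contribution of $\{\rho\ge\varepsilon\}$ to $\oint p\,d\xi=\int p\,\Gamma^{-1/2}d\rho$ therefore converges to
$$
C_\sigma\int_{-1}^{v_\varepsilon}\frac{v\,(1-v)^{-\delta}}{\sqrt{1-v^2}}\,dv,\qquad v_\varepsilon=1-\frac{\varepsilon^\sigma}{2(\sigma+1)},\quad C_\sigma>0.
$$
Since $\delta>0$, comparison of $v$ with $-v$ shows that this is positive for small $\varepsilon$. Fix such an $\varepsilon$, so small that eventually $s\le-1$ on $\{\rho\le\varepsilon\}$.

The part of the orbit with $\rho\le\varepsilon$ and $p<0$ is at most one arc, and $0<\rho\le|J|$ on it. There $\alpha^2+v^2\le1$, so $\dot\alpha=W-\alpha^2\ge|v|$. Hence $\int|v|\,d\xi\le2$ on the arc, and the arc contributes at least $-2|J|$ to $\oint p\,d\xi$. This tends to zero, contradicting $\langle p\rangle<0$. This proves (13).

Now take a limit trajectory with $A$ small. By Lemma 5, the number $\tau$ and the values of $|J|,|E|$ at $y_0=-2-\tau$ are as small as we wish. Apply Lemma 3 on $[-2+\eta,-2+2\eta]$; its constant is uniform for $A\le1$. It shows that $J$ has a first zero $y_c\le-2+2\eta$.

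On $[y_0,y_c]$, as long as $-\eta\le E\le0$, (13) and $|p|\le\rho$ give
$$
0\ge E'\ge-(2\mu/\delta)J'.
$$
Hence $-\eta<E\le E(y_0)<0$ on the whole interval. Because $\rho\ge-E_h$, the limit $J$ is strictly increasing near $y_c$. Thus $y_*\to y_c$, and the lemma follows from Lemma 5 and (9). ∎

The next lemma keeps the matching point away from $y=2$, where the main well degenerates.

**Lemma 8.** *There are $y_2\in(1,2)$ and $\varepsilon>0$ such that, for small $h$ and all $A\in[A_0,A_1]$, the left solution satisfies*
$$
J(y_2)\le-h^{3/2}\quad\Longrightarrow\quad E(y_2)>\varepsilon .
$$

*Proof.* Otherwise take counterexamples with $y_2\to2$, $\varepsilon\to0$ and $h\to0$. Their limit trajectory has $J(2)\le0$ and $E(2)\le0$. By (6), both vanish. Lemma 3 gives $J<0$ on $[1,2)$, and Lemma 4 gives $D>0$ there.

For $y\ge1$ and $J<0$, the formula
$$
U=\frac{J^2}{4\rho}-\frac J2(y+g)+\frac\rho4(y+g)^2-\rho
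$$
shows that $U-\frac12\rho g$ is convex. So $\Sigma$ is a single periodic orbit, with turning points $0<\rho_-<\rho_+$. Its action and period are
$$
\mathcal I=\int_{\rho_-}^{\rho_+}\sqrt{\frac{E-U}\rho}\,d\rho>0,\qquad T=\int_{\rho_-}^{\rho_+}\frac{d\rho}{\sqrt{\rho(E-U)}} .
$$
By (10),
$$
\mathcal I'=\frac T2\langle E'-vJ'+p\rangle=\frac{\delta T}2\operatorname{Cov}(\rho,v)\ge-\frac{\delta T}4\operatorname{Cov}(\rho,g). \tag{14}
$$
The last step uses $2v=J/\rho-y-g$ and the fact that $J/\rho$ increases with $\rho$.

Put $k=\rho_+^{\sigma-1}/(2\sigma+2)$ and $\Delta=\rho_+-\rho_-$. The second divided difference of $\rho^{\sigma+1}$ increases with each node. At $(\rho_-,\rho,\rho_+)$ it is therefore at least its value $\rho_+^{\sigma-1}$ at $(0,0,\rho_+)$. It follows that
$$
E-U\ge k(\rho_+-\rho)(\rho-\rho_-),\qquad\text{and so}\qquad\mathcal I\ge\frac\pi8\Delta^2\sqrt{k/\rho_+}.
$$
On the orbit, $g_\rho\le2\sigma k$ and $(\rho-\rho_-)/\sqrt\rho\le\Delta/\sqrt{\rho_+}$. Therefore
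$$
T\operatorname{Cov}(\rho,g)\le2\sigma k\int_{\rho_-}^{\rho_+}\frac{(\rho-\rho_-)^2}{\sqrt{\rho(E-U)}}\,d\rho\le\pi\sigma\Delta^2\sqrt{k/\rho_+}\le8\sigma\mathcal I .
$$
By (14), $\mathcal I'\ge-2(\sigma-1)\mathcal I$. Thus $\mathcal I$ is bounded below by a positive constant on $[1,2)$.

On the other hand, (6) gives $(y-2+g)\rho\le E+J$ on $\Sigma$. So $\rho_+\to0$ as $y\to2$. Then $\mathcal I\le2\sqrt{\rho_+(|E|+\rho_+)}\to0$, a contradiction. ∎

Now fix $Y\ge3$ so large that (9) holds with $\bar A=A_1$, with all the factors $O(|y|^{-1})$ at most $\frac12$ in modulus. We also require that the left solutions with $A\le A_1$ have $s<-2$ on $y\le-Y$. For $A\in[A_0,A_1]$ they then satisfy
$$
J(-Y)<0,\qquad E(-Y)\le-c<0. \tag{15}
$$

## 5. The right solutions

**Lemma 9.** *There are $r>0$ and $y_3\in(y_2,2)$ with the following properties for small $h$. Consider right solutions of amplitude $B\in[0,e^{-r/h}]$. Let $y_R$ be the largest crossing in $[-Y,y_3]$, and set $y_R=-Y$ if there is none.*

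*(a) The function $y_R$ is continuous in $(B,h)$. If $y_R>-Y$, it is a downward crossing.*

*(b) If $y_R>-Y$, then, uniformly as $h\to0$,*
$$
J(y_R)\le-h^{3/2},\qquad E(y_R)\ge-o(1),\qquad\Phi(y_R)\le o(1).
$$
*If $y_R\ge0$, then also $E(y_R)=o(1)$.*

*(c) We have $y_R=-Y$ for $B=0$, and $y_R>y_2$ for $B=e^{-r/h}$.*

*Proof.* Put $\eta=(2-y_2)/5$ and $y_0=y_2+2\eta$. Choose $a>0$ so that $1-s^2/4\ge a^2$ whenever $|y-y_0|\le\eta$ and $\rho$ is small. Set $r=a\eta$, and choose $y_3\in(y_2+4\eta,2)$ with $6(2-y_3)<r/2$.

Let $\mathcal N=\rho+h^2|Q'|^2$. By (9), $\mathcal N\le CB$ on $[Y,\infty)$. On $[4-y_3,Y]$, as long as $\rho\le1$, (6) shows that $E+J$ is comparable to $\mathcal N$. Since $|(E+J)'|\le C\mathcal N$, we get $\mathcal N\le CB$ there too. On $[y_3,4-y_3]$ we use $h|\mathcal N'|\le3\mathcal N$, which follows from (4). Altogether, for small $h$,
$$
\mathcal N\le e^{-r/(2h)}\quad\text{on }[y_3,\infty). \tag{16}
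$$
So $\rho(y_3)<\rho_b$ and $D(y_3)\ge c$. Lemma 4(a) now gives (a).

(b) At a crossing $\rho\ge c$, and $|h\rho'|\le C$. Hence $J(y_R)\le J(y_3)-ch\le-h^{3/2}$. The bound on $\Phi$ follows from (8) and (16). The statements about $E$ follow from (16) and Lemma 4(b), since $(y_R,y_3]$ contains no crossing.

(c) The case $B=0$ is clear. Suppose that $B=e^{-r/h}$ and $y_R\le y_2$ along a sequence $h\to0$. On $(y_2,y_3]$ we then have $\rho<\rho_b$, so $W>0$ wherever $\rho>0$. Thus $R$ is convex there.

By Lemma 4(b), $\int_{y_2}^{y_3}R^2\to0$. Convexity gives $R\to0$ uniformly on $|y-y_0|\le\eta$. Hence $h^2R''\ge a^2R$ on that interval, in the sense of distributions.

The maximum principle gives $R\le Ce^{-a\eta/h}=CB$ for $|y-y_0|\le h$. The interior estimate for (2) in the variable $y/h$ then gives $h|Q'(y_0)|\le CB$. So $|H(y_0)|\le CB^2$.

By convexity and (16), $\rho\le B^{1/2}$ on $[y_0,\infty)$. With (9), this gives $\int_{y_0}^\infty g^2\rho\le CB^{3/2}$. Also by (9), $R$ drops by at least $c\sqrt B$ across a fixed interval $[Y,Y']$, so $\int_Y^\infty|Q'|^2\ge cB$. Since $H(\infty)=0$, (7) yields
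$$
CB^2\ge-H(y_0)\ge ch^2B-CB^{3/2}.
$$
This is false for small $h$. ∎

## 6. Matching: proof of Theorem 1

We use the following form of the Poincaré–Miranda theorem.

**Lemma 10.** *Let $f:[-1,1]^3\to\mathbb R^3$ be continuous. Suppose that, for each $i$, we have $\zeta_if_i(\zeta)>0$ whenever $|\zeta_i|=1$ and $f_j(\zeta)=0$ for all $j<i$. Then $f$ has a zero.*

*Proof.* Put $\tilde f_i=f_i+L\zeta_i\sum_{j<i}|f_j|$. For large $L$, compactness gives $\zeta_i\tilde f_i>0$ on the entire faces $|\zeta_i|=1$. By the Poincaré–Miranda theorem $\tilde f$ has a zero, and this is a zero of $f$. ∎

Fix $h_1>0$ so small that the preceding lemmas apply for all $h\le h_1$, and that the $o(1)$ terms in Lemma 9 are small compared with the fixed constants used below. It may be chosen arbitrarily small.

By transversality and compactness, there is an integer $k$ exceeding the number of crossings in $[-Y,y_3]$ of every left solution with $h=h_1$ and $A\in[A_0,A_1]$. For $h\le h_1$, let $y^{(k)}$ be the $k$-th downward crossing of the left solution in $[-Y,y_3]$, or $\infty$ if there is none. Set
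$$
y_L=\min\{y^{(k)},\,y_*,\,y_2\}\in(-Y,y_2].
$$
This is continuous in $(A,h)$, because crossings are transversal and $J$ is strictly increasing.

Let $J_L,E_L,\Phi_L$ be the values for the left solution at $y_L$. Let $J_R,E_R,\Phi_R$ be the values at $y_R$ for the right solution of amplitude $\beta e^{-r/h}$, where $0\le\beta\le1$. Note that $J_L\le0$. Define
$$
f_1=y_R-y_L,\qquad f_2=E_L-E_R,\qquad f_3=J_L-J_R .
$$
By Lemma 9(c), $f_1<0$ at $\beta=0$ and $f_1>0$ at $\beta=1$.

Suppose now that $f_1=0$. Then $y_R>-Y$, so Lemma 9(b) applies. Together with Lemma 8, it gives
$$
y_L\in\{y_*,y_2\}\quad\Longrightarrow\quad f_2>0\ \text{ or }\ f_3>0. \tag{17}
$$
Indeed, if $y_L=y_*$, then $f_3=-J_R>0$. If $y_L=y_2$ and $f_3\le0$, then $J_L\le-h^{3/2}$. In that case $E_L>\varepsilon$, while $E_R=o(1)$.

Still assuming $f_1=0$, we check the four sides of a rectangle $[A_0,A_1]\times[h_0,h_1]$.

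1. **On $A=A_0$, we have $f_2<0$.** This follows from Lemmas 7 and 9(b).

2. **On $h=h_0$, we have $f_2<0$, if $h_0<h_1$ is small enough.** There are at most $k$ downward crossings in $[-Y,y_L]$, and $k$ is fixed. By Lemma 4(b) and (15), $E_L\le-c+o(1)$ as $h\to0$, uniformly in $A$. Also $E_R\ge-o(1)$.

3. **On $h=h_1$, we have $f_2>0$ or $f_3>0$.** This follows from the choice of $k$ and (17).

4. **On $A=A_1$, we have $f_2>0$ or $f_3<0$.** Lemma 6 gives $\Phi_L\ge1$. If $y_L\le0$, the claim follows from
$$
2\sigma f_2+y_Lf_3=\Phi_L-\Phi_R\ge\tfrac12 .
$$
If $y_L>0$, then $2\sigma E_L\ge\Phi_L\ge1$ and $E_R=o(1)$, so $f_2>0$.

By items 3 and 4, $f_2>0$ at the corner $(A_1,h_1)$.

Let $\pi(\zeta_3)$, for $-1\le\zeta_3\le1$, run from $(A_1,h_0)$ to $(A_0,h_1)$ along the sides $h=h_0$ and $A=A_0$. Put
$$
\beta=\frac{1+\zeta_1}2,\qquad(A,h)=\frac{1-\zeta_2}2\,\pi(\zeta_3)+\frac{1+\zeta_2}2\,(A_1,h_1).
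$$
The sign conditions above are the hypotheses of Lemma 10. Hence $f_1=f_2=f_3=0$ for some parameters, and necessarily $\beta>0$.

By (17), $y_L=y^{(k)}$ for these parameters. The left and right solutions thus have a downward crossing at the same point, with the same $J$ and $E$. They therefore have the same $\rho=\rho_b$, the same $p$, and the same $q=-\sqrt{\rho_bD}$. Their Cauchy data agree up to a constant phase, so the two solutions coincide up to that phase.

This solution satisfies (3) at both ends, and $h\le h_1$. Theorem 1 is proved. ∎

## 7. Blow-up: proof of Theorem 2

The profile $Q$ is not in $L^2$. We modify its tail and solve backward from the singular time, following the idea of Merle [M] and Bourgain–Wang [BW].

We use the following facts from [HO], valid for $\sigma\ge1$. Data in $H^2$ give a solution in $C_tH^2$, on a time interval depending only on the $H^2$ norm. Solutions are unique in $L^\infty_tH^2$, and they conserve mass.

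**Step 1: an approximate solution.** By (2) and (3), $Q\in C^3$ and $|Q^{(j)}(y)|\le C(1+|y|)^{-\mu-j}$ for $j\le3$. Away from $x=0$ and for small $|t|$, the function $S$ is smooth up to $t=0$, with $S(0,x)=c_\pm|hx|^{-\nu}$.

Choose a small $d>0$ and a function $u_*$ such that:

- $u_*$ is smooth and nowhere zero on $\mathbb R\setminus\{x_1,\dots,x_m\}$;
- $u_*=S(0,\cdot-x_j)$ for $|x-x_j|\le2d$;
- $u_*$ is a constant multiple of $|x|^{-1}$ for large $|x|$;
- $\|u_*\|_{L^2}^2=M$.

The last condition can be met because $2\mu<1$. Choose the cutoffs $\chi_j$ equal to $1$ near $\{|x-x_j|\le d\}$ and supported in $\{|x-x_j|<2d\}$.

On $\Omega=\{\min_j|x-x_j|\ge d\}$, the functions $u_*'/u_*$ and $|u_*|^{2\sigma}$ are bounded, as are all their derivatives. Solving (1) formally in powers of $t$ gives
$$
V=u_*\Big(1+\sum_{l=1}^Nt^la_l(x)\Big),
$$
where the $a_l$ and all their derivatives are bounded on $\Omega$. The error in (1) is $O(|t|^N)$ in $H^2(\Omega)$. For $d\le|x-x_j|\le2d$, the function $V$ is the Taylor polynomial in $t$ of $S(t,x-x_j)$. Hence
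$$
u_a=\sum_j\chi_jS(t,\cdot-x_j)+\Big(1-\sum_j\chi_j\Big)V
$$
solves (1) up to an error $\mathcal R$ with $\|\mathcal R(t)\|_{H^2}\le C_N|t|^N$.

For a function $f$ at time $t$, write $\tilde f(\xi)=|t|^{\mu/2}f(|t|^{1/2}\xi)$. If $|t|$ is small enough, depending on $N$, then
$$
\|\tilde u_a\|_{W^{3,\infty}}+\|\partial_\xi\tilde u_a\|_{L^4}\le C, \tag{18}
$$
with $C$ independent of $N$.

**Step 2: energy estimates.** Let $G(z)=|z|^{2\sigma}$ and $\gamma=\min(1,2\sigma-2)$, so that $G\in C^{2,\gamma}_{\rm loc}$. If $u=u_a+w$ solves (1), then
$$
w_t=iw_{xx}-G(u)w_x-\big(G(u)-G(u_a)\big)\partial_xu_a+i\mathcal R .
$$
Put $n_l(t)=\|\tilde w(t)\|_{H^l}$. As long as $n_2\le1$, we claim that
$$
|t\,n_1'|\le Kn_1+C_N|t|^N,\qquad|t\,n_2'|\le K(n_2+n_1^\gamma)+C_N|t|^N, \tag{19}
$$
with $K\ge1$ independent of $N$.

To see this, differentiate the equation up to twice and pair it with the corresponding derivative of $w$. Since $G(u)$ is real, the highest-order term can be integrated by parts. For $H^2$ solutions this is justified by mollification and Friedrichs' commutator lemma.

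After rescaling, (18) and $H^1\subset L^\infty$ bound the remaining nonlinear terms in $L^2$ by $Cn_l$, with one exception. The exception occurs for $l=2$ and is
$$
\big(G''(\tilde u)-G''(\tilde u_a)\big)[\partial_\xi\tilde u_a,\partial_\xi\tilde u_a]\,\partial_\xi\tilde u_a .
$$
Its $L^2$ norm is at most $C\|\tilde w\|_\infty^\gamma\|\partial_\xi\tilde u_a\|_{L^4}^2\le Cn_1^\gamma$. Differentiating the scaling weights contributes $Cn_l$. This proves (19).

In the same way, after increasing $K$, any two solutions $u,\hat u$ with $n_2\le1$ satisfy
$$
\Big|\,t\,\frac d{dt}\|u-\hat u\|_{L^2}\Big|\le K\|u-\hat u\|_{L^2}. \tag{20}
$$

**Step 3: passage to the limit.** Fix $N$ with $\gamma N>K$. Take $t_n\uparrow0$, and let $u_n$ solve (1) with $u_n(t_n)=u_a(t_n)$. Integrating (19) backward from $t_n$ gives
$$
n_1(t)\le C|t|^N,\qquad n_2(t)\le C|t|^{\gamma N},
$$
uniformly in $n$. For a fixed small $|t_0|$, these bounds improve the assumption $n_2\le1$. Hence $u_n$ exists and satisfies them on $[t_0,t_n]$.

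For $n'>n$ and $t\le t_n$, (20) gives
$$
\|u_{n'}(t)-u_n(t)\|_{L^2}\le C|t|^K|t_n|^{N-K}.
$$
By interpolation with the $H^2$ bound, $u_n$ converges in $H^1$, locally uniformly on $[t_0,0)$. The limit $u$ solves (1) and is locally bounded in $H^2$. By local existence and uniqueness, $u\in C([t_0,0);H^2)$. Undoing the scaling,
$$
\|u(t)-u_a(t)\|_{H^2}\le C|t|^{\gamma N-1}\to0 .
$$
Therefore
$$
u(t)-\sum_j\chi_jS(t,\cdot-x_j)\ \longrightarrow\ \Big(1-\sum_j\chi_j\Big)u_*\qquad\text{in }H^2 .
$$
Since $|S(t,x)|\le C|x|^{-\mu}$, dominated convergence gives $u(t)\to u_*$ in $L^2$. The conserved mass is thus $M$. Finally,
$$
\|S_x(t)\|_{L^2}=h^{1/2}\lambda^{-\mu-1/2}\|Q'\|_{L^2},\qquad\|S(t)\|_{L^\infty}=\lambda^{-\mu}\|Q\|_{L^\infty},
$$
and these give the stated rates. ∎
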